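\documentclass[reqno]{amsart}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
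\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lt}{\mathfrak{l}}

\title[Tracy--Widom fluctuations in the Anderson model]{Tracy--Widom fluctuations of eigenfunctions\\ in the two-dimensional Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Anderson operator
\[
H=-\tfrac12\Delta+\lambda V\quad\text{on }\ell^2(\Z^2)
\]
at weak disorder and at energies below the free band. For Gaussian $V$, we prove that the logarithm of a typical eigenfunction of fixed energy has Tracy--Widom GUE fluctuations, and converges to the directed landscape, at distances $\lambda^{-4}|\log\lambda|^6\ll|y|\ll\lambda^{-4-1/250}$. The main step holds for general sub-Gaussian potentials with bounded density: the logarithm of the Green function is close in law to the solution of the KPZ equation, with an explicit rate, in every direction and far beyond the crossover length. The proof builds on the probabilistic approach of Gu and Tsai to the Wong--Zakai theorem.
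\end{abstract}
\maketitle

\section{Introduction and main results}

Localized eigenfunctions of a random Schr\"odinger operator decay exponentially; see \cite{AW}. Much less is known about the random correction to this decay. In two dimensions, physicists have argued since \cite{NSS,MKSW} that the tail is a sum over nearly directed paths, which should place it in the Kardar--Parisi--Zhang (KPZ) class. Simulations find the exponent $1/3$ and the Tracy--Widom law for the logarithm of the conductance \cite{SOP}, of wave packets \cite{MGL}, and of eigenfunctions \cite{IGGLM}. In this article we prove this prediction, in a regime of weak disorder, for the Anderson operator
\begin{equation}\label{e.H}
(Hf)(x)=\tfrac12\sum_{x'\sim x}\big(f(x)-f(x')\big)+\lambda V(x)f(x),\qquad x\in\Z^2 .
\end{equation}

The variables $V(x)$ are i.i.d., with mean zero, variance one and a bounded density, and
\[
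\Lambda(a):=\log\E e^{-aV(0)}\le C_0a^2,\qquad a\in\R .
\]
The uniform and Gaussian laws are examples. The free operator has spectrum $[0,4]$. We fix $E_0$ and consider energies $E$ and directions $(1,\alpha)$ with
\begin{equation}\label{e.range}
\lambda^2|\log\lambda|^{50}\le -E\le E_0,\qquad |\alpha|\le1 .
\end{equation}
Lattice symmetries give all other directions. The spectrum of $H$ is $[0,4]+\lambda\operatorname{supp}V$, so for small $\lambda$ this range always contains energies in the spectrum. Up to a power of the logarithm, it reaches the scale $\lambda^2|\log\lambda|$ on which the disorder is expected to move the band edge.

Define $\theta\in\R^2$, $\theta_1>0$, by $\cosh\theta_1+\cosh\theta_2=2-E$ and $\sinh\theta_2=\alpha\sinh\theta_1$. Set
\begin{equation}\label{e.scales}
v=\sinh\theta_1,\qquad D=\frac{\cosh\theta_2+\alpha^2\cosh\theta_1}{v},\qquad
\e=\frac{\lambda^2}{v^2},\qquad W=\frac D\e,\qquad L=\frac D{\e^2}.
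\end{equation}
Then $v\asymp\theta_1\asymp|E|^{1/2}$ and $D\asymp1/v$. The lengths $L$ and $W$ are the longitudinal and transversal KPZ scales. For fixed $E$ they are of order $\lambda^{-4}$ and $\lambda^{-2}$. We write
\[
u(x)=x_2-\alpha x_1,\qquad \hat x=\big(x_1/L,\ u(x)/W\big).
\]
For $t>0$ and $(s,a)\in\R^2$, let $x_t(s,a)\in\Z^2$ have coordinates $x_1=\lfloor Lts\rfloor$ and $x_2=\lfloor\alpha x_1+2^{1/3}t^{2/3}Wa\rfloor$. The decay rate in the results below is a deterministic vector $m=m(\lambda,E,\alpha)$, defined in \eqref{e.m}. It satisfies $|m-\theta|\le Cv\sqrt\e$.

To speak of a typical eigenfunction, consider \eqref{e.H} on a discrete torus $\T$, with normalized eigenpairs $(E_j,\psi_j)$. The density of states $\mathsf n(E)$ and a probability law $\P_E$ on functions $\varphi$ are defined by
\begin{equation}\label{e.palm}
\E\sum_j\psi_j(0)^2\,F\Big(E_j,\frac{\psi_j}{\psi_j(0)}\Big)=\int_\R \mathsf n(E)\,\E_E[F(E,\varphi)]\,dE .
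\end{equation}
Thus $\P_E$ describes an eigenfunction $\psi$ of energy $E$, seen from a site sampled from $|\psi|^2$. Section~\ref{s.eigen} gives an explicit version for every $E$. Let $\mathcal L$ denote the directed landscape \cite{DOV}.

\begin{theorem}\label{t.eigen}
Let $V$ be standard Gaussian, and fix $E<0$ and $|\alpha|\le 1$. Let $\lambda\to0$, let $\T$ be any torus of side at least $3\lambda^{-8}$, and let $|\log\lambda|^6\ll t\ll\lambda^{-1/250}$. Then under $\P_E$, with $y=x_t(s,a)$,
\[
(t/2)^{-1/3}\Big(\log|\varphi(y)|+m\cdot y+\frac{st}{24}\Big)\Longrightarrow\mathcal L(0,0;a,s)
\]
in the sense of finite-dimensional distributions in $(s,a)\in(0,\infty)\times\R$. In particular, the limit at $(s,a)=(1,0)$ is the Tracy--Widom GUE law.
\end{theorem}

The theorem rests on a quantitative result for the Green function. Let $\cB=[-\lambda^{-8},\lambda^{-8}]^2\cap\Z^2$. For $S\subset\Z^2$ write $H_S=\ind_SH\ind_S$ and $G_S=(H_S-E)^{-1}$. Below, $G$ is either $G_S$ for a finite $S\supset\cB$, or the boundary value $(H-E-\mathrm i0)^{-1}$ on $\Z^2$. In the second case we assume that it exists almost surely, which holds for Lebesgue-almost every $E$. Put
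\[
\mathsf h(x,y)=\log\big(vW|G(x,y)|\big)+m\cdot(y-x).
\]
Let $\cZ(s,a;s',a')$ be the fundamental solution of the stochastic heat equation (SHE) $\partial_s\cZ=\frac12\partial_a^2\cZ+\cZ\xi$, with $\xi$ a space-time white noise. Its logarithm is the narrow wedge solution of the KPZ equation.

\begin{theorem}\label{t.green}
Assume \eqref{e.range} and set $T=\e^{-1/500}$. Let $x^i,y^i\in\Z^2$, $1\le i\le J$, satisfy $x^i_1<y^i_1$ and $\hat x^i,\hat y^i\in[-T,T]^2$. Suppose that any two of the numbers $\hat x^i_1,\hat y^i_1$ are equal or differ by at least $1/T$. Then, for small $\lambda$ and all $F\in C_b^6(\R^J)$,
\[
\Big|\E F\big((\mathsf h(x^i,y^i))_{i\le J}\big)-\E F\big((\log\cZ(\hat x^i;\hat y^i))_{i\le J}\big)\Big|\le C\|F\|_{C^6}\,\e^{1/500}.
\]
The constant $C$ and the threshold for $\lambda$ depend only on $J$, $E_0$ and the law of $V$.
\end{theorem}

At distances of order $L$, this is convergence to the KPZ equation. At larger distances it gives the following.

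\begin{corollary}\label{c.landscape}
Assume \eqref{e.range}, and let $\lambda\to0$ and $1\ll t\ll\e^{-1/500}$. In the sense of finite-dimensional distributions over $s<s'$ and $a,a'\in\R$,
\[
(t/2)^{-1/3}\Big(\mathsf h\big(x_t(s,a),x_t(s',a')\big)+\frac{(s'-s)t}{24}\Big)\Longrightarrow\mathcal L(a,s;a',s').
\]
\end{corollary}

The exponents $50$ and $1/500$ are not optimized. We do not treat the limit $|y|\to\infty$ at fixed $\lambda$, or energies in the free band.

Localization at weak disorder and negative energies goes back to \cite{Aiz,Klo}, and the recent preprint \cite{OAI} obtains pure point spectrum at all energies in two dimensions for the uniform law. These works do not address fluctuations. For random walks crossing a random potential, renewal methods compare quenched and annealed decay rates \cite{IV,Zyg}. For directed polymers, convergence to the SHE was proved in \cite{AKQ} and extended to mixing environments in \cite{Par}; Tracy--Widom limits beyond the crossover scale were obtained in \cite{KQ,Ran}. The closest result is that of Quastel, Ram\'irez and Vir\'ag \cite{QRV}. They prove convergence to the KPZ equation, at the crossover scale, for the Wick-ordered heat equation with planar white noise. Wick ordering removes the self-interaction of the path, and with it the semigroup property, so that model is not generated by a Schr\"odinger operator. They announce an extension to the parabolic Anderson model. To our knowledge, no KPZ-type limit theorem was known for the Green function or the eigenfunctions of \eqref{e.H}.

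Our starting point is the idea of Gu and Tsai \cite{GT}. They average the noise in the Feynman--Kac formula and split the resulting exponent in two. The self-interaction of each path has a finite range of dependence and produces only a renormalization constant. The interaction between different paths converges to Brownian local time. We apply this to a static potential, with the first coordinate playing the role of time. Since the path can backtrack and $E$ may lie in the spectrum, we must first discard atypical pieces of path by an estimate in a fixed environment. We then compare with the SHE one thin slab at a time, by Lindeberg's method. The use of a few moments over short time intervals for such a comparison is borrowed from Tsai \cite{Tsai}. For eigenfunctions, we show that conditioning on an eigenvalue at $E$ affects the potential only in a small core.

\subsection*{Outline and conventions}
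Section~\ref{s.walk} expresses the moments of a slab through random walk functionals and compares them with those of the SHE. Section~\ref{s.green} proves Theorem~\ref{t.green} and Corollary~\ref{c.landscape}, and Section~\ref{s.eigen} proves Theorem~\ref{t.eigen}.

Constants $C,c>0$ may change between lines and depend only on $J$, $E_0$ and the law of $V$; in Section~\ref{s.eigen} they depend on $E$. We take $\lambda$ small throughout. All errors are measured in powers of
\[
Q=\e^{-1/50}.
\]
By \eqref{e.range}, $|\log\lambda|\le CQ$ and $\lambda\le CQ^{-25}$. In particular, any fixed power of $1/\lambda$ is at most $e^{CQ}$. The Gaussian density of variance $s$ is $\rho_s$, and distances on the lattice are in the $\ell^\infty$ norm.

We use the following known results. The field $\cZ$ is continuous and strictly positive, satisfies the Chapman--Kolmogorov equation, and is independent over disjoint time intervals \cite{AJRS}. Its moments are \cite{BC}
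\begin{equation}\label{e.shemom}
\E\prod_{i\le n}\frac{\cZ(0,a_i;s,a_i')}{\rho_s(a_i'-a_i)}=\bE\exp\sum_{i<i'}\lt_{ii'},\qquad \lt_{ii'}=\int_0^s\delta\big(B_i(s')-B_{i'}(s')\big)ds',
\end{equation}
where the $B_i$ are independent Brownian bridges from $a_i$ to $a_i'$. Wu \cite{Wu}, extending the one-point result of \cite{ACQ}, proved that as $t\to\infty$, locally uniformly in law,
\begin{equation}\label{e.wu}
(t/2)^{-1/3}\Big(\log\cZ\big(ts,2^{1/3}t^{2/3}a;\,ts',2^{1/3}t^{2/3}a'\big)+\frac{(s'-s)t}{24}\Big)\Longrightarrow\mathcal L(a,s;a',s').
\end{equation}
Finally, the Green function of any subset of $\Z^2$ or of a torus obeys the fractional moment bound \cite{AM,AW}
\begin{equation}\label{e.frac}
\E|G(x,y)|^{1/2}\le C\lambda^{-1/2}.
\end{equation}

\section{Feynman--Kac Formula and Random Walk Functionals}\label{s.walk}

Let $\bP_x$ be the law of the continuous-time walk $\omega$ that starts at $x$ and jumps by $\pm e_i$ at rate $\frac12e^{\pm\theta_i}$. Let $\bP^0_x$ be the law with $\theta$ replaced by $0$. Under $\bP_x$ the coordinates are independent, $\omega_1$ has drift $v$, and $u(\omega)$ is a martingale of variance $Dv$ per unit time. Put $A_t=-\lambda\int_0^tV(\omega(s))ds$, and let $\tau_\cB$ be the exit time from $\cB$. When $H_\cB>E$, the Feynman--Kac formula and a change of measure give
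\begin{equation}\label{e.fk}
e^{\theta\cdot(y-x)}G_\cB(x,y)=\int_0^\infty\bE_x\big[e^{A_t};\ \omega(t)=y,\ t<\tau_\cB\big]dt .
\end{equation}
For a finite path with occupation times $\ell(x)$ we write $A=-\lambda\sum_x\ell(x)V(x)$, so that $\E e^A=\exp\sum_x\Lambda(\lambda\ell(x))$.

We cut paths into blocks. Set
\[
b=\lceil Q^{24}/v\rceil,\qquad \sigma^2=Db,\qquad t_0=\lceil4b/v\rceil,\qquad \varsigma=b/L=\sigma^2/W^2 .
\]
Then $\sigma^2\asymp t_0\asymp Q^{24}/v^2$, $\lambda^2t_0\asymp Q^{-26}$ and $\varsigma\asymp Q^{-76}$. A \emph{block} of width $b'\in[b,2b)$ is a path from a site $w$ to the column $\{x_1=w_1+b'\}$. We use two laws on blocks. The \emph{hitting law} is that of $\omega$ stopped when it first reaches this column. The \emph{Green law} is
\[
v\int_0^\infty\bP_w\big(\omega|_{[0,t]}\in\cdot\,,\ \omega_1(t)=w_1+b'\big)dt .
\]
It has mass one, because the total time spent in a visited column is exponential with mean $1/v$.

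A path, translated to start at the origin, is \emph{good} if its duration is at most $t_0$, it satisfies
\[
-Q^2/v\le\omega_1\le8b\quad\text{and}\quad|u(\omega)|\le Q\sigma
\]
at all times, and it spends time at most $Q^3$ at each site and at most $Q^2/v$ in each column. Otherwise it is \emph{bad}. Good paths satisfy
\begin{equation}\label{e.l2}
\lambda^2\sum_x\ell(x)^2\le\lambda^2t_0Q^3\le CQ^{-23}.
\end{equation}

\begin{lemma}\label{l.bad}
For an integer $i\ge0$, let $\cD_i$ be the event that, for some $t\in[i,i+1)$, the path $\omega|_{[0,t]}$ is bad and $\omega_1(t)-\omega_1(0)\le2b$. Then $\bP(\cD_i)\le e^{-cQ^2}$ for $i<t_0$, and $\bP(\cD_i)\le e^{-cv^2i}$ for $i\ge t_0$. Hence, under either law, a block is bad with probability at most $e^{-cQ^2}$.
\end{lemma}

\begin{proof}
Start the walk at $0$. We have $\bP(\omega(s)=0)\le\bP^0(\omega(s)=0)\le C/(1+s)$ and $\log t_0\le CQ$. By the Markov property, the time spent at $0$ up to $t_0$ satisfies
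\begin{equation}\label{e.site}
\bE[\ell_{t_0}(0)^n]\le n!\,(CQ)^n
\end{equation}
under both laws. Thus each visited site, and each visited column, violates its occupation bound with conditional probability at most $e^{-cQ^2}$. The expected number of sites visited by time $t_0$ is at most $Ct_0\le e^{CQ}$. The walk ever reaches $\omega_1<-Q^2/v$ with probability at most $e^{-2\theta_1Q^2/v}$. The remaining two spatial bounds fail on $[0,t_0]$ with probability at most $e^{-cQ^2}$, by Doob's inequality for exponential martingales. This proves the claim for $i<t_0$.

For $\mu=cv$ with $c$ small, $\exp(-\mu\omega_1(t)+\frac34\mu vt)$ is a supermartingale. If $t\ge i\ge t_0$ and $\omega_1(t)\le2b\le vt/2$, its value is at least $e^{\mu vi/4}$. This proves the second bound. The last assertion follows by summing over $i$, since $v^2t_0\asymp Q^{24}$.
\end{proof}

We now identify the renormalization constant. Call a block \emph{regular} if it has width $b$ and is given the hitting law. Write $u$ for its transversal displacement. Wald's identities and Burkholder's inequality give $\bE u=0$, $\bE u^2=\sigma^2$ and $\bE u^4\le C\sigma^4$. On good blocks, the self-interaction $f=\sum_x\Lambda(\lambda\ell(x))$ lies in $[0,CQ^{-23}]$ by \eqref{e.l2}. We absorb it into the law of the block:
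\[
d\sP=Z^{-1}\,\ind_{\rm good}\,e^{f+\zeta u}\,d\bP ,
\]
where $Z$ normalizes the mass and $\zeta$ is chosen so that $\sE u=0$. At $\zeta=0$ the mean of $u$ is $O(Q^{-23}\sigma)$. Its derivative in $\zeta$ is the variance, which is of order $\sigma^2$ for $|\zeta|\le1/(Q\sigma)$. So the choice is possible, and
\begin{equation}\label{e.density}
|\zeta|\le CQ^{-23}/\sigma,\qquad \frac{d\sP}{d\bP}=\ind_{\rm good}\big(1+O(Q^{-22})\big),\qquad \sE u^2=\sigma^2\big(1+O(Q^{-22})\big).
\end{equation}

We also write $\sP$ for the law of one or several independent concatenations of such blocks. Since $Q^2/v<b$, only consecutive blocks can intersect. For $n\le12$ and $0\le a_i\le2\lambda Q^3$, Taylor's formula gives
\begin{equation}\label{e.taylor}
\Lambda\Big(\sum_{i\le n}a_i\Big)-\sum_{i\le n}\Lambda(a_i)=\big(1+O(Q^{-22})\big)\sum_{i<i'}a_ia_{i'} .
\end{equation}
Two consecutive blocks, with occupation times $\ell$ and $\ell'$, share at most $CQ^2/v$ columns. Their interaction therefore satisfies
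\begin{equation}\label{e.h}
0\le h:=\sum_x\big[\Lambda(\lambda\ell+\lambda\ell')-\Lambda(\lambda\ell)-\Lambda(\lambda\ell')\big](x)\le C\lambda^2\,\frac{Q^2}v\,\frac{Q^2}v\,Q^3=CQ^{-43}.
\end{equation}
With $\bar h=\sE h$, we define $m$ by
\begin{equation}\label{e.m}
(m-\theta)\cdot x=-\frac{\log Z+\bar h}{b}\,x_1+\zeta u(x).
\end{equation}
By \eqref{e.density} and \eqref{e.h}, $|m-\theta|\le CQ^{-35}v\le Cv\sqrt\e$.

To a block of given width and law we attach the random kernel
\begin{equation}\label{e.Kbar}
\bar K(w,w')=e^{(m-\theta)\cdot(w'-w)}\,\bE_w\big[e^A;\ \text{the block is good and ends at }w'\big].
\end{equation}
For a regular block, $\bar K(w,w')=\sE_w[e^{A-f-\bar h};\text{ the block ends at }w']$.

Set $\eta=Q^{-1/2}$. A \emph{slab} is the strip between two columns at distance $\eta'L$, with $\eta'\in[\eta,3\eta]$. We divide it into $k\asymp Q^{75.5}$ regular blocks followed by one \emph{buffer}, of width in $[b,2b)$, which may carry either law. Let $P(w,w')$ be the probability that the buffer block from $w$ is good and ends at $w'$. This kernel is deterministic. Define
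\[
\cT=\bar K_1\cdots\bar K_k\,P,\qquad \cA(a,a')=W\,\cT([a],[a']),\qquad a,a'\in\R .
\]
Here $[a]$ is the site $x$ of the relevant boundary column with $u(x)\in(Wa-1,Wa]$. Good blocks backtrack by less than $b$, so the kernels $\cT$ of different slabs in a partition are independent.

Consider $n\le6$ kernels $\cA_i$ of the same slab, which differ at most in the law of the buffer. Averaging over $V$ gives
\begin{equation}\label{e.mom}
\E\prod_{i\le n}\cA_i(a_i,a_i')=\sE\Big[\exp\Big(\sum_iX_i+\widetilde Y\Big)\,\Pi\Big],\qquad \Pi=\prod_{i\le n}WP_i\big(\text{end of path }i,\,[a_i']\big).
\end{equation}
Under $\sP$ the $n$ paths are independent, start at the sites $[a_i]$, and have $k$ blocks each. The self-interaction $X_i$ is the sum of the $k-1$ junction terms $h$ along path $i$, minus $k\bar h$. By \eqref{e.taylor}, the mutual interaction is
\begin{equation}\label{e.Y}
\widetilde Y=\big(1+O(Q^{-22})\big)\sum_{i<i'}Y_{ii'},\qquad Y_{ii'}=\lambda^2\sum_x\ell_i(x)\ell_{i'}(x),
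\end{equation}
where $\ell_i$ is the occupation time of path $i$.

\subsection{Local limit estimates}
Let $S_j$ be the transversal displacement after $j$ blocks, with law $\mathsf p_j$ on $\Z-\alpha jb$. Let $\mathsf q_j$ be the law on $\Z$ of the difference of two independent copies.

\begin{lemma}\label{l.llt}
For $z$ in the relevant lattice,
\begin{align}
&|\mathsf q_j(z)-\rho_{2j\sigma^2}(z)|\le C(\sigma\sqrt j)^{-1}\big(j^{-1/2}+Q^{-22}\big), && j\ge1,\label{e.llt1}\\
&\mathsf p_j(z)=\rho_{j\sigma^2}(z)\big(1+O(Q^{-18})\big), && j\ge Q^{50},\ |z|\le2Q^2\sigma\sqrt j,\label{e.llt2}\\
&\sP\big(|S_j|>x\sigma\sqrt j\big)\le2e^{-cx^2}, && 0\le x\le\sqrt j/Q.\label{e.llt3}
\end{align}
\end{lemma}

\begin{proof}
For $|\beta|\le1/(Q\sigma)$, let $\Gamma(\beta)=\log\sE e^{\beta u}$ and $d\sP_\beta=e^{\beta u-\Gamma(\beta)}d\sP$. The density of $\sP_\beta$ with respect to $\ind_{\rm good}\bP$ lies between $c$ and $C$. Hence $\Gamma''\asymp\sigma^2$, and the third absolute moment of $u$ is at most $C\sigma^3$. Chernoff's bound gives \eqref{e.llt3}.

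Under $\bP$, the duration $\tau$ of a regular block is independent of $\omega_2$, and $\bP(\tau\le b/2v)\le e^{-cQ^{24}}$. Given $\tau$, the characteristic function of $u$ at $\xi$ has modulus at most $e^{-\tau(1-\cos\xi)}$. It follows that the atoms of $u$ are at most $C/\sigma$. It also follows that, for any fixed $c_0>0$, the characteristic function has modulus at most $1-c$ on $c_0/\sigma\le|\xi|\le\pi$. Both properties pass to $\sP_\beta$ by the two-sided bound on the density. Let $\phi_\beta$ be the characteristic function of $u-\Gamma'(\beta)$ under $\sP_\beta$, and apply Fourier inversion. For small $c_0$, the third moment bound gives
\[
\int_{|\xi|\le c_0/\sigma}\big|\phi_\beta^j-e^{-j\Gamma''(\beta)\xi^2/2}\big|\,d\xi\le\frac C{\sigma j}.
\]
For $j\ge2$, the other frequencies contribute at most $(1-c)^{j-2}\int_{-\pi}^\pi|\phi_\beta|^2\le C(1-c)^j/\sigma$, by Parseval's identity. Thus
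\begin{equation}\label{e.llt0}
\big|\sP_\beta(S_j=z)-\rho_{j\Gamma''(\beta)}(z-j\Gamma'(\beta))\big|\le C/(\sigma j),
\end{equation}
the case $j=1$ being the bound on atoms. The same argument for $|\phi_0|^2$, together with \eqref{e.density}, gives \eqref{e.llt1}.

For \eqref{e.llt2}, choose $\beta$ with $j\Gamma'(\beta)=z$, so that $|\beta|\le CQ^2/(\sigma\sqrt j)$. Then $\mathsf p_j(z)=e^{j\Gamma(\beta)-\beta z}\,\sP_\beta(S_j=z)$ and
\[
j\Gamma(\beta)-\beta z=-\frac{z^2}{2j\Gamma''(0)}+O(Q^6j^{-1/2})=-\frac{z^2}{2j\sigma^2}+O(Q^{-18}).
\]
Now apply \eqref{e.llt0}, using $\Gamma''(\beta)=\sigma^2(1+O(Q^{-22}))$.
\end{proof}

\subsection{Exponential moments}
We need a form of Kac's moment bound and a standard consequence of it.

\begin{lemma}\label{l.kac}
\textup{(a)} Let $y_0=0$, and let $y_1,y_2,\ldots$ be a finite nonnegative sequence adapted to $(\cF_j)$. Suppose that $y_j+\sE[\sum_{i>j}y_i|\cF_j]\le\kappa$ for all $j\ge0$. Then $Y=\sum_jy_j$ satisfies $\sE[Y^n|\cF_0]\le n!\,\kappa^{n-1}\sE[Y|\cF_0]$ for $n\ge1$, and $\sE e^{Y/2\kappa}\le2$.

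\textup{(b)} Let $Y_l\ge0$ be a finite sequence adapted to $(\cG_l)$, and put $\bar Y_l=\sE[Y_l|\cG_{l-1}]$. Suppose that $\kappa\le1/4$ and $\sE[Y_l^n|\cG_{l-1}]\le n!\,\kappa^{n-1}\bar Y_l$ for all $n\ge1$. Then, with probability at least $1-2e^{-x}$,
\[
\Big|\sum_l(Y_l-\bar Y_l)\Big|\le\sqrt\kappa\,\Big(2\sum_l\bar Y_l+x\Big).
\]
\end{lemma}

\begin{proof}
For (a), bound $Y^n$ by $n!\sum_{j_1\le\dots\le j_n}y_{j_1}\cdots y_{j_n}$ and sum over $j_n,\ldots,j_2$ in turn, conditioning each time on the past. For (b), expanding the exponential gives $\sE[e^{\pm Y_l/\sqrt\kappa}|\cG_{l-1}]\le\exp(\pm\bar Y_l/\sqrt\kappa+2\bar Y_l)$. Multiply over $l$ and use Markov's inequality.
\end{proof}

Group the $k$ blocks of a slab into $M=\lceil Q^{16}\rceil$ consecutive \emph{cells}, with $k_l\in\{\lfloor k/M\rfloor,\lceil k/M\rceil\}$ blocks in cell $l$. Put $\eta_l=k_l\varsigma$ for $l<M$ and $\eta_M=\eta'-\sum_{l<M}\eta_l$. Then $k_l\asymp Q^{59.5}$, $\eta_l\asymp Q^{-16.5}$ and $\eta_M=k_M\varsigma+O(\varsigma)$. Define
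\[
\Psi(s,z)=\int_0^s\rho_{2s'}(z)\,ds',\qquad\text{so that}\qquad 0\le\Psi(s,z)\le\sqrt s,\quad|\partial_z\Psi|\le\tfrac12 .
\]
This is the mean intersection local time, up to time $s$, of two Brownian motions started at distance $z$. For two paths whose transversal positions after $l$ cells are $Wz_l$ and $Wz_l'$, set
\begin{equation}\label{e.sharp}
Y^\sharp=\sum_{l=1}^{M-1}\Psi(\eta_l,z_{l-1}-z_{l-1}').
\end{equation}

\begin{proposition}\label{p.exp}
Let $X$ be the self-interaction of one path and $Y$ the mutual interaction of two, as in \eqref{e.mom}--\eqref{e.Y}. Uniformly in the starting points,
\[
\sE e^{\pm Q^5X}\le C,\qquad \sE e^{cQ^{1/4}Y}+\sE e^{cQ^{1/4}Y^\sharp}\le C,\qquad \sP\big(|Y-Y^\sharp|>CQ^{-1}\big)\le Ce^{-Q^3}.
\]
The first bound also holds with any $k'\le k$ in place of $k$.
\end{proposition}

\begin{proof}
The junction terms with even index are independent, and so are those with odd index. By \eqref{e.h}, the Cauchy--Schwarz inequality and Hoeffding's lemma,
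\[
\log\sE e^{\pm Q^5X}\le CQ^{10}kQ^{-86}+CQ^{-38}\le C.
\]

Let $d_j\in\Z$ be the transversal difference of the two paths after $j$ blocks. Write $Y=\sum_jy_j+Y^{\rm off}$, where $y_j\le CQ^{-23}$ is the interaction of the two blocks with index $j$. The remainder comes from pairs of indices $(j,j+1)$. As in \eqref{e.h},
\[
Y^{\rm off}\le CQ^{-43}\sum_{j<k}\ind\{|d_j|\le3Q\sigma\}.
\]
By \eqref{e.llt1}, Lemma~\ref{l.kac}(a) applies to the right side with $\kappa=CQ^{-42}\sqrt k\le CQ^{-4.25}$. Hence
\begin{equation}\label{e.off}
\sE\exp(cQ^{4.25}Y^{\rm off})\le2 .
\end{equation}

Next let $\mathsf y(d)=\sE[y_1|d_0=d]$. This function vanishes for $|d|>2Q\sigma$. Summing over $d$ gives $\lambda^2\sum_{i\in\Z}(\sE\,\ell^{\rm col}(i))^2$, where $\ell^{\rm col}(i)$ is the time that a block from the origin spends in column $i$. Under the hitting law,
\[
\bE\,\ell^{\rm col}(i)=g(i)-g(i-b),\qquad g(i)=v^{-1}\min(1,e^{2\theta_1i}).
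\]
The sum of the squares of these numbers is $v^{-2}(b+O(1/v))$. By \eqref{e.density} and Lemma~\ref{l.bad},
\[
\sum_d\mathsf y(d)=\e b\,\big(1+O(Q^{-22})\big).
\]
Note that $\e b/W=\varsigma$ and $\e b/\sigma=\sqrt\varsigma$. Therefore \eqref{e.llt1} yields, for $j\ge1$,
\[
\sE[y_{j+1}|d_0=d]=\sum_{d'}\mathsf y(d')\,\mathsf q_j(d'-d)=\varsigma\rho_{2j\varsigma}(d/W)+O\Big(\sqrt\varsigma\,\Big(\frac Qj+\frac{Q^{-22}}{\sqrt j}\Big)\Big).
\]
Since $|\partial_s\rho_{2s}|\le Cs^{-3/2}$, replacing the Riemann sum by an integral costs $O(\sqrt\varsigma)$. Thus, for every $k'\le k$,
\begin{equation}\label{e.comp}
\sE\Big[\sum_{j\le k'}y_j\,\Big|\,d_0=d\Big]=\Psi(k'\varsigma,d/W)+O(Q^{-22}).
\end{equation}

By \eqref{e.comp}, Lemma~\ref{l.kac}(a) applies to $\sum_{j\le k}y_j$ with $\kappa=CQ^{-1/4}$. With \eqref{e.off}, this bounds the exponential moment of $Y$. Let $Y_l$ be the sum of the $y_j$ over cell $l$, and $\bar Y_l$ its conditional mean given the earlier cells. For $l<M$, \eqref{e.comp} shows that $\bar Y_l$ differs from the $l$th term of \eqref{e.sharp} by $O(Q^{-22})$. Moreover $\bar Y_l\le CQ^{-8}$ for all $l\le M$. Hence Lemma~\ref{l.kac}(a) applies to $Y^\sharp$ with $\kappa=CQ^{-1/4}$, and
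\[
\sum_{l\le M}\bar Y_l=Y^\sharp+O(Q^{-6}).
\]
Within one cell, Lemma~\ref{l.kac}(a) holds with $\kappa=CQ^{-8}$. We may thus use Lemma~\ref{l.kac}(b) with this $\kappa$ and $x=Q^3$. Outside an event of probability $Ce^{-Q^3}$ we also have $Y^\sharp\le Q^3$ and $Y^{\rm off}\le Q^{-1}$. The last claim follows.
\end{proof}

\subsection{Comparison with the stochastic heat equation}

\begin{proposition}\label{p.match}
Consider a slab of width $\eta'L$. If $n\le6$ and $|a_i-a_i'|\le Q\sqrt\eta$ for all $i$, then
\[
\E\prod_{i\le n}\frac{\cA_i(a_i,a_i')}{\rho_{\eta'}(a_i'-a_i)}=\E\prod_{i\le n}\frac{\cZ(0,a_i;\eta',a_i')}{\rho_{\eta'}(a_i'-a_i)}+O(Q^{-1}).
\]
\end{proposition}

\begin{proof}
Put $\varrho=\prod_i\rho_{\eta'}(a_i'-a_i)\ge e^{-CQ^2}$. With $z_{i,0}=a_i$ and $z_{i,M}=a_i'$, define
\[
I=\int_{\R^{n(M-1)}}\exp\Big(\sum_{i<i'}Y^\sharp_{ii'}(z)\Big)\prod_{i\le n}\prod_{l\le M}\rho_{\eta_l}(z_{i,l}-z_{i,l-1})\,dz,
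\]
where $Y^\sharp_{ii'}$ is \eqref{e.sharp} for the sequences $z_{i,\cdot}$ and $z_{i',\cdot}$. We compare both moments with $I$.

\emph{Step 1: the SHE.} The local time at $0$ of a Brownian bridge of duration $s$ satisfies $\bP(\lt>x)\le e^{-cx^2/s}$, whatever the endpoints. So \eqref{e.shemom} is bounded, and by H\"older's inequality it changes by $O(Q^{-8})$ if we omit the local time of the last cell. Call the truncated local times $\lt'_{ii'}$. Then
\[
\E\prod_i\cZ(0,a_i;\eta',a_i')=\bE\Big[e^{\sum\lt'_{ii'}}\prod_i\rho_{\eta_M}\big(a_i'-B_i(\eta'-\eta_M)\big)\Big]+O(Q^{-8}\varrho),
\]
where the $B_i$ are now free Brownian motions. The local time of cell $l$ has conditional mean exactly the $l$th term of \eqref{e.sharp}. By Kac's formula it satisfies the hypothesis of Lemma~\ref{l.kac}(b) with $\kappa=CQ^{-8}$. Hence the bounds on $Y$ and $Y^\sharp$ in Proposition~\ref{p.exp} hold, by the same proof, for $\lt'_{ii'}$ and $Y^\sharp_{ii'}$. On the exceptional event we use the Cauchy--Schwarz inequality and $\rho_{\eta_M}\le Q^9$. This gives
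\[
\E\prod_i\cZ(0,a_i;\eta',a_i')=\big(1+O(Q^{-1})\big)I+O(Q^{-8}\varrho),\qquad\text{and so}\quad I\le C\varrho .
\]

\emph{Step 2: the lattice.} By Proposition~\ref{p.exp} and \eqref{e.Y}, the exponent in \eqref{e.mom} equals $\sum Y^\sharp_{ii'}+O(Q^{-1})$ outside an event of probability $Ce^{-Q^3}$. Both exponentials have bounded second moments, and $\Pi\le W^n\le e^{CQ}$. Therefore
\[
\E\prod_i\cA_i(a_i,a_i')=\big(1+O(Q^{-1})\big)\,\sE\big[e^{\sum Y^\sharp_{ii'}}\,\Pi\big]+O(e^{-Q^3/3}).
\]
Write the last expectation as a sum over the positions at the $M-1$ inner cell boundaries, and each such sum as $W\int dz$. We obtain the integral $I$ with $\rho_{\eta_l}$ replaced by $W\mathsf p_{k_l}$, followed by the buffer kernel when $l=M$, and with all points rounded to the lattice.

In both integrals, the region where some $|z_{i,l}-z_{i,l-1}|$ exceeds $Q^2\sqrt{\eta_l}$ contributes at most $e^{-cQ^4}$. This follows from the Cauchy--Schwarz inequality, the exponential moments of $Y^\sharp$, and \eqref{e.llt3} or the Gaussian tail bound. On the complementary region, \eqref{e.llt2} compares each of the $nM$ transition factors with a Gaussian density, up to a factor $1+O(Q^{-18})$. Rounding and the buffer shift an argument by $O(Q\sqrt\varsigma)$ and a variance by $O(\varsigma)$. This changes a factor by $1+O(Q^3k_l^{-1/2})=1+O(Q^{-18})$. Rounding changes $Y^\sharp$ by at most $CM/W\le CQ^{-34}$. So the ratio of the two integrands is $1+O(Q^{-2})$. Combining this with Step 1 and dividing by $\varrho$ completes the proof.
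\end{proof}

\begin{corollary}\label{c.avg}
For $i\le J$, let $\pi_i$ be probability measures on $\{|a-a'|\le Q\sqrt\eta\}$, and put
\[
R_i=\int\frac{\cA_i(a,a')}{\rho_{\eta'}(a'-a)}\,d\pi_i,\qquad R_i'=\int\frac{\cZ(0,a;\eta',a')}{\rho_{\eta'}(a'-a)}\,d\pi_i .
\]
The joint moments of $(R_i-1)_i$ and $(R_i'-1)_i$ of order at most six differ by $O(Q^{-1})$. Moreover $\E(R_i-1)^6+\E(R_i'-1)^6\le CQ^{-3/4}$.
\end{corollary}

\begin{proof}
The first claim follows by integrating Proposition~\ref{p.match}. The $j$th Wiener chaos of $\cZ/\rho_{\eta'}$ has second moment $\bE\,\lt_{12}^j/j!\le(C\sqrt\eta)^j$. By hypercontractivity, $\|\cZ/\rho_{\eta'}-1\|_{L^6}\le C\eta^{1/4}$. Minkowski's inequality gives $\E(R_i'-1)^6\le C\eta^{3/2}=CQ^{-3/4}$, and the first claim transfers this bound to $R_i$.
\end{proof}

\section{Proof of Theorem~\ref{t.green}}\label{s.green}

Since $1/T=Q^{-1/10}\gg\eta$, we can partition the strips between consecutive columns $x^i_1,y^i_1$ into slabs, with at least two in each strip. The total number of slabs is $N\le2Q^{0.6}$. Let $(x,y)$ be one of the $J$ pairs, and number the slabs between $x$ and $y$ from $1$ to $N'$. Give the last buffer the Green law and the other buffers the hitting law. Define
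\[
U=W\,(\cT_1\cdots\cT_{N'})(x,y).
\]
Equivalently, $U$ is the composition on $\R$ of the $N'$ kernels $\cA$, evaluated at $(\hat x_2,\hat y_2)$. We first show that $U$ approximates the Green function.

\begin{lemma}\label{l.apriori}
With probability at least $1-C\lambda$, we have $|\lambda V|\le1$ on $\cB$ and $H_\cB>E$, and for all $w,w'\in\cB$ and integers $i\ge0$,
\begin{equation}\label{e.apriori}
\bE_w\big[e^{3A_i};\ i<\tau_\cB\big]\le e^{CQ(1+i/t_0)},\qquad 0\le G_\cB(w,w')\le e^{CQ-cv|w-w'|}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $V$ follows from its Gaussian tails. We have
\[
\sum_x\ell_{t_0}(x)^2\le2\int_0^{t_0}\Big(\int_s^{s+t_0}\ind\{\omega(s')=\omega(s)\}\,ds'\Big)ds,
\]
and each inner integral has the law of $\ell_{t_0}(0)$ for the walk started at $0$. By Jensen's inequality and \eqref{e.site}, for $i\le t_0$,
\[
\E\,\bE_we^{3A_i}\le\bE_0\exp\big(18C_0\lambda^2t_0\,\ell_{t_0}(0)\big)\le2 .
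\]
The same holds under $\bP^0$. By Markov's inequality and a union bound, with probability $1-\lambda$ we have $\bE_we^{3A_i}\le e^{CQ}$ for all $w\in\cB$ and $i\le t_0$, under both laws. The Markov property of the walk now gives the first bound in \eqref{e.apriori}, again under both laws.

Since $Q/t_0\ll v^2\asymp|E|$, the semigroup $e^{-t(H_\cB-E)}$ decays. Hence $H_\cB>E$. By H\"older's inequality,
\[
G_\cB(w,w')\le\int_0^\infty e^{Et+CQ(1+t/t_0)}\,\bP^0_w(\omega(t)=w')^{2/3}\,dt .
\]
Insert the Chernoff bound $\bP^0_w(\omega(t)=w')\le e^{-\mu|w-w'|+C\mu^2t}$, with $\mu$ a small multiple of $v$.
\end{proof}

\begin{proposition}\label{p.reduce}
With probability at least $1-C\lambda$,
\[
vW\,e^{m\cdot(y-x)}G(x,y)=\big(1+O(Q^{-8})\big)U+O(e^{-cQ^2}).
\]
\end{proposition}

\begin{proof}
We work on the event of Lemma~\ref{l.apriori}.

\emph{Step 1: restriction to $\cB$.} The resolvent identity reads
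\[
G(x,y)-G_\cB(x,y)=\tfrac12\sum_{w\in\cB,\ w'\notin\cB,\ w\sim w'}G_\cB(x,w)\,G(w',y).
\]
By \eqref{e.frac}, with probability $1-\lambda$ all the factors $|G(w',y)|$ are at most $e^{CQ}$. We have $|x|,|y|\le\lambda^{-5}$ and $v\ge\lambda$. So \eqref{e.apriori} bounds the right side by $e^{-c\lambda^{-7}}$, while $vWe^{m\cdot(y-x)}\le e^{C\lambda^{-5}}$. We may therefore replace $G$ by $G_\cB$.

Apply the strong Markov property in \eqref{e.fk} at the hitting times of the block boundaries. This gives
\begin{equation}\label{e.product}
v\,e^{m\cdot(y-x)}G_\cB(x,y)=(K_1K_2\cdots K_{n_*})(x,y),\qquad n_*\le\lambda^{-5}.
\end{equation}
Here $K_j$ is defined as in \eqref{e.Kbar}, except that the block is required to stay in $\cB$ and is not required to be good. Split $K_j=K_j^{\rm good}+K_j^{\rm bad}$ accordingly, so that $K_j^{\rm good}\le\bar K_j$. A chain of good blocks from $x$ never leaves $\cB$. Hence the term of \eqref{e.product} with only good factors is $(\bar K_1\cdots\bar K_{n_*})(x,y)$. Below, $\|\cdot\|$ denotes the largest row sum over starting points in $\cB$.

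\emph{Step 2: buffers.} Let $\bar K$ be the kernel \eqref{e.Kbar} of a buffer. If $P(w,w')=0$, then $\bar K(w,w')=0$. Otherwise $\bar K(w,w')/P(w,w')$ is $1+O(Q^{-22})$ times an average of $e^A$ over good paths. For $q=\pm Q^{11.5}$ and each good path, \eqref{e.l2} gives $\E e^{qA}\le C$. By Jensen's inequality, $\E(\bar K/P)^q\le C$. Hence, outside an event of probability $e^{-cQ^2}$,
\[
e^{-Q^{-9.5}}P(w,w')\le\bar K(w,w')\le e^{Q^{-9.5}}P(w,w')
\]
for all buffers, all $w\in\cB$ and all $w'$. So replacing every buffer kernel by $P$ changes any product of kernels by a factor $1+O(Q^{-8})$. In particular, the term with only good factors equals $(1+O(Q^{-8}))U/W$.

\emph{Step 3: runs of good blocks.} Consider a product of consecutive kernels $\bar K_j$, with buffers replaced by $P$. It factors into independent full or partial slabs. The mean row sum of each factor is at most $\sE e^X\le\exp(CQ^{-5})$, by Proposition~\ref{p.exp} and Jensen's inequality. The mean row sum of the whole product is thus at most $C$. By Markov's inequality and a union bound, with probability $1-\lambda$,
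\[
\|K_j^{\rm good}\cdots K_{j'}^{\rm good}\|\le e^{CQ}\qquad\text{for all }j\le j'.
\]

\emph{Step 4: bad blocks.} Decompose according to the integer part $i$ of the duration. For either law, since $|\lambda V|\le1$ on $\cB$,
\[
\sum_{w'}K_j^{\rm bad}(w,w')\le C\sum_{i\ge0}\bE_w\Big[e^{A_i}\sup_{s\le i+1}e^{\zeta u(\omega(s)-w)};\ i<\tau_\cB,\ \cD_i\Big].
\]
By Doob's inequality, the third moment of the supremum is at most $Ce^{C\zeta^2(i+1)}$, and $\zeta^2\le C/t_0$. H\"older's inequality, \eqref{e.apriori} and Lemma~\ref{l.bad} give
\[
\|K_j^{\rm bad}\|\le\sum_{i\ge0}e^{CQ(1+i/t_0)}\,\bP(\cD_i)^{1/3}\le e^{-cQ^2}.
\]
A term of \eqref{e.product} with $i$ bad factors contains at most $i+1$ runs of good ones. The sum of all terms with a bad factor is therefore at most $\sum_{i\ge1}n_*^i\,e^{CQ(i+1)}e^{-ciQ^2}\le e^{-c'Q^2}$. Since $W\le e^{CQ}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.green}]
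Take the white noise independent of $V$. For a pair $(x,y)$, each of the three quantities $U$, $\cZ(\hat x;\hat y)$ and $\rho_{\hat y_1-\hat x_1}(\hat y_2-\hat x_2)$ is a composition of one kernel per slab. Multiply each slab kernel by $\chi(a,a')=\ind\{|a-a'|\le Q\sqrt\eta\}$, and call the results $U^\chi$, $\cZ^\chi$ and $\rho^\chi$. By \eqref{e.llt3}, Proposition~\ref{p.exp} and the Cauchy--Schwarz inequality, the jumps removed from $\E\cT$ have row sums at most $e^{-cQ^2}$. Using the independence of slabs, and Gaussian tails for the other two quantities, we get
\begin{equation}\label{e.trunc}
\E[U-U^\chi]+\E[\cZ-\cZ^\chi]+(\rho-\rho^\chi)\le e^{-cQ^2}.
\end{equation}
All three differences are nonnegative. Also $\rho\ge e^{-CT^3}=e^{-CQ^{0.3}}$.

Consider a hybrid composition, in which each slab carries one of the kernels $\chi\cA$, $\chi\cZ$ or $\chi\rho$. Single out one slab, and let $\Theta>0$ be the value of the composition when that slab carries $\chi\rho$. With $\chi\cA$ or $\chi\cZ$ in its place, the value is $\Theta R$ or $\Theta R'$, in the notation of Corollary~\ref{c.avg}. Both $\Theta$ and the measure $\pi$ are determined by the other slabs, so we may condition on them. We use this observation twice.

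First, $\P(R<\frac12)+\P(R'<\frac12)\le CQ^{-3/4}$. Passing from $\rho^\chi$ to $U^\chi$ or to $\cZ^\chi$ one slab at a time, we find that
\[
\min(U^\chi,\cZ^\chi)\ge2^{-N}\rho^\chi\ge e^{-Q}
\]
outside an event of probability $CNQ^{-3/4}\le CQ^{-0.15}$. Together with \eqref{e.trunc} and Proposition~\ref{p.reduce}, this gives
\begin{equation}\label{e.logs}
|\mathsf h(x,y)-\log U^\chi|+|\log\cZ-\log\cZ^\chi|\le CQ^{-8}
\end{equation}
outside an event of probability $CQ^{-0.15}$.

Second, we pass from $U^\chi$ to $\cZ^\chi$ one slab at a time, for all $J$ pairs together. If pair $i$ does not cross the current slab, put $R_i=R_i'=1$. The function
\[
(R_i)_{i\le J}\longmapsto F\big((\log\Theta_i+\log R_i)_{i\le J}\big)
\]
differs from its Taylor polynomial of degree five at $(1,\ldots,1)$ by at most $C\|F\|_{C^6}\max_i|R_i-1|^6$. When $\max_i|R_i-1|\le\frac12$ this is Taylor's theorem. Otherwise it holds because the function and the coefficients of the polynomial are bounded by $C\|F\|_{C^6}$. By Corollary~\ref{c.avg}, one replacement changes the expectation of $F$ by at most $C\|F\|_{C^6}Q^{-3/4}$. Summing over the slabs and using \eqref{e.logs}, the total error is at most $C\|F\|_{C^6}Q^{-0.15}\le C\|F\|_{C^6}\e^{1/500}$.
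\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.landscape}]
For small $\lambda$, any fixed finite family of points $x_t(s,a)$ satisfies the hypotheses of Theorem~\ref{t.green}. Translating a test function and dilating it by $(t/2)^{1/3}\ge1$ does not increase its $C^6$ norm. The claim therefore follows from \eqref{e.wu}. Rounding to the lattice is harmless because the convergence there is locally uniform.
\end{proof}

\section{Proof of Theorem~\ref{t.eigen}}\label{s.eigen}

In this section $V$ is standard Gaussian and $E<0$ is fixed. Put $r=\lceil|\log\lambda|^2\rceil$, and define the \emph{core} $\cC=[-4r,4r]^2\cap\Z^2$. We embed $\cB$ in each torus and couple all potentials so that they agree on $\cB$. For a square or torus $S$, let $E_1(S)\le E_2(S)\le\cdots$ be the eigenvalues of $H_S$.

We begin with the rank-one formula for $\P_E$; compare \cite{SW}. Fix $x\in S$. Almost surely, $E$ is not an eigenvalue of $H_{S\setminus\{x\}}$. There is then a unique function $\varphi_S^x$ on $S$ that equals $1$ at $x$ and solves $(H_S-E)\varphi=0$ away from $x$. It is an eigenfunction exactly when $V(x)$ takes the value
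\[
V_S^x=\lambda^{-1}\Big(E-2+\tfrac12\sum_{x'\sim x}\varphi_S^x(x')\Big).
\]
Let $\nu_S^x$ be the finite measure on potentials obtained by sampling $V$ away from $x$, setting $V(x)=V_S^x$, and weighting by $\lambda^{-1}\rho_1(V_S^x)$. Under $\nu_S^x$ the eigenvalue $E$ is simple; call its normalized eigenfunction $\psi$. First-order perturbation theory gives $\lambda\,dV_S^x/dE=\psi(x)^{-2}$. Changing variables from $V(x)$ to $E$, we obtain
\begin{equation}\label{e.rankone}
\E\sum_j\psi_j(x)^2F(E_j,V)=\int_\R dE\int F(E,V)\,d\nu_S^x .
\end{equation}
So $\mathsf n(E)$ is the mass $|\nu_\T^0|$, and we take $\P_E$ to be the law of $\varphi_\T^0$ under $\nu_\T^0/|\nu_\T^0|$. By dominated convergence, the inner integral in \eqref{e.rankone} is continuous in $E$ for bounded continuous $F$, also after insertion of a factor $\psi(x')^2$. Therefore, for every $E$,
\begin{equation}\label{e.switch}
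\psi(x)^2\,d\nu_S^0=\psi(0)^2\,d\nu_S^x .
\end{equation}
We drop the superscript when $x=0$, and compare the measures $\nu_S$ as measures on the potential away from $0$.

\begin{proposition}\label{p.couple}
One can couple $\varphi\sim\P_E$ with an i.i.d.\ Gaussian potential $\widetilde V$, with Green function $\widetilde G_\cB$, so that with probability at least $1-C\lambda$,
\[
\big|\log|\varphi(y)|-\log\widetilde G_\cB(0,y)\big|\le C|\log\lambda|^2\qquad\text{for all }|y|\le\lambda^{-5}.
\]
\end{proposition}

This implies Theorem~\ref{t.eigen}. Indeed, $\e\asymp\lambda^2$, so Corollary~\ref{c.landscape} applies to $\widetilde G_\cB$, and both $|\log\lambda|^2$ and $\log(vW)$ are $o(t^{1/3})$.

Call a site \emph{deep} if $\lambda V(x)\le E/2$. This has probability at most $e^{-c/\lambda^2}$. If $x$ is not deep, $E'\le3E/4$ and $(H-E')f(x)=0$, then
\begin{equation}\label{e.decay}
|f(x)|\le e^{-c}\max_{x'\sim x}|f(x')| .
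\end{equation}
By iteration, solutions decay exponentially into regions without deep sites. Let $p=\P(E_1(\cB)\le E)$. This event requires a deep site, and it is implied by $2+\lambda V(0)\le E$. Hence
\begin{equation}\label{e.p}
e^{-C/\lambda^2}\le p\le e^{-c/\lambda^2}.
\end{equation}
Exceptional events must be small compared with $p$. The next two lemmas provide such bounds.

\begin{lemma}\label{l.torus}
Outside an event of $\P$-probability $e^{-\lambda^{-3}}$, we have $|\varphi_\T(y)-\varphi_\cB(y)|\le e^{-c\lambda^{-6}}$ for all $|y|\le\lambda^{-5}$. Moreover,
\[
\|\nu_\T-\nu_\cB\|_{TV}\le\lambda^{21}p,\qquad |\nu_\cB|\ge c\lambda^{15}p .
\]
\end{lemma}

\begin{proof}
The probability that $\cB$ has more than $\lambda^{-2}$ deep sites is at most $e^{-c\lambda^{-4}}$. Consider the Green functions of $\T\setminus\{0\}$ and of $\cB'\setminus\{0\}$, for all concentric squares $\cB'\subset\cB$. By \eqref{e.frac}, outside an event of probability $e^{-c\lambda^{-4}}$, all their entries indexed by $\cB$ are at most $e^{\lambda^{-4}}$ in modulus. In particular $|\varphi_\T|,|\varphi_\cB|\le2e^{\lambda^{-4}}$ on $\cB$.

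Off these two events, the outer half of $\cB$ contains a square annulus of width $c\lambda^{-6}$ without deep sites. Let $\cB'$ be the square whose boundary runs along the middle of this annulus. By \eqref{e.decay}, both $\varphi_\T$ and $\varphi_\cB$ are at most $e^{-c\lambda^{-6}}$ in modulus on the outer boundary of $\cB'$. Their difference vanishes at $0$ and solves the eigenvalue equation in $\cB'\setminus\{0\}$. The bound on the Green function of that set proves the first claim. It also bounds $|V_\T-V_\cB|$. Since $\rho_1$ is bounded and Lipschitz, the total variation bound follows from \eqref{e.p}.

For the lower bound, let $\T_0$ be the torus of side $\lceil3\lambda^{-8}\rceil$ and $p_0=\P(E_1(\T_0)\le E)$. Then $p\le p_0\le\frac12$. The function $E_1(\T_0)$ is $\lambda$-Lipschitz in $V$. The Gaussian isoperimetric inequality \cite{Bor} thus gives
\[
\P\big(E_1(\T_0)\le E+\lambda s\big)\ge\Phi\big(\Phi^{-1}(p_0)+s\big),\qquad s\ge0,
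\]
where $\Phi$ is the normal distribution function. Let $s\downarrow0$, and use \eqref{e.rankone}, translation invariance and continuity in $E$. We get
\[
|\T_0|\,|\nu_{\T_0}|\ge\lambda^{-1}\rho_1(\Phi^{-1}(p_0))\ge cp/\lambda .
\]
Now apply the total variation bound with $\T=\T_0$.
\end{proof}

\begin{lemma}\label{l.well}
For a suitable constant $C_1$, let $\cG$ be the event that
\begin{enumerate}
\item[(i)] no site of $\cB\setminus[-2r,2r]^2$ is deep;
\item[(ii)] $H_{\cC\setminus\{0\}}-E\ge\lambda^{41}$;
\item[(iii)] $\lambda V\le C_1$ on $\cB\setminus\{0\}$.
\end{enumerate}
Then $\nu_S(\cG^c)\le C\lambda^{21}p$ for $S=\cB$ and for $S=\cC$.
\end{lemma}

\begin{proof}
\emph{Step 1: from $\nu$ to $\P$.} Let $x\in S$, and let $\mathcal E$ be an event that is preserved when $V(x)$ is lowered. We have $\rho_1(a)\le C(1+|a|)\Phi(a)$, and $V(x)\le V_S^x$ implies $E_1(\cB)\le E_1(S)\le E$. Treating the case $|V_S^x|>\lambda^{-2}$ separately, we obtain
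\begin{equation}\label{e.transfer}
\nu_S^x(\mathcal E)\le C\lambda^{-3}\,\P\big(E_1(\cB)\le E,\ \mathcal E\big)+e^{-\lambda^{-3}}.
\end{equation}
For large $C_1$, \eqref{e.transfer} and \eqref{e.p} show that (iii) fails with $\nu_S$-mass at most $p^2$. Also $|\nu_S^x|\le C\lambda^{-3}p$. Summing \eqref{e.switch} over $x$ gives
\begin{equation}\label{e.center}
\nu_S\big(\psi(0)^2\le\lambda^{40}\big)\le\lambda^{40}\sum_{x\in S}|\nu_S^x|\le C\lambda^{21}p .
\end{equation}

\emph{Step 2: there is only one well.} Choose $\chi$ supported on a square of $r\times r$ sites, with $\sum\chi^2=1$ and $\sum|\nabla\chi|^2\le Cr^{-2}$. Let $\chi_z$ be its translates, and let $f$ be the normalized ground state of $H_\cB$. Then
\[
\sum_z\|\chi_zf\|^2=1,\qquad\sum_z\langle\chi_zf,H\chi_zf\rangle\le E_1(\cB)+Cr^{-2}.
\]
So if $E_1(\cB)\le E+r^{-2}$, some $r\times r$ square $S'$ that meets $\cB$ has $E_1(S')\le E+Cr^{-2}$. Subtracting $C/(\lambda r^2)$ from $V$ on $S'$ lowers this energy to at most $E$. The shift has $\ell^2$ norm $C/(\lambda r)$. The Cameron--Martin formula, H\"older's inequality and \eqref{e.p} give
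\[
\P\big(E_1(S')\le E+Cr^{-2}\big)\le p^{1-1/r}e^{C/(r\lambda^2)}\le p\,e^{C/(r\lambda^2)}.
\]
A union bound over $S'$ yields
\begin{equation}\label{e.near}
\P\big(E_1(\cB)\le E+r^{-2}\big)\le p\,e^{C/(r\lambda^2)}.
\end{equation}
If two deep sites of $\cB$ are at distance greater than $r$, one of them lies outside $S'$. By independence and another union bound,
\begin{equation}\label{e.two}
\P\big(E_1(\cB)\le E,\ \text{two deep sites of $\cB$ are at distance}>r\big)\le p\,e^{-c/\lambda^2}.
\end{equation}

\emph{Step 3: the well has a spectral gap.} A second eigenfunction $f$ of $H_\cB$ changes sign, because it is orthogonal to the positive ground state. The off-diagonal entries of $H$ are nonpositive. Hence the positive and negative parts of $f$ satisfy $\langle f_\pm,Hf_\pm\rangle\le E_2(\cB)\|f_\pm\|^2$. So if $E_2(\cB)\le E+r^{-2}$, there are two disjoint sets of sites, and the values of $V$ on either one force the event in \eqref{e.near}. The van den Berg--Kesten inequality \cite{BK}, which holds for products of continuous laws \cite{AGH}, bounds the probability of such a disjoint occurrence by the square of the probability of the event. Thus
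\begin{equation}\label{e.gap}
\P\big(E_2(\cB)\le E+r^{-2}\big)\le p^2e^{C/(r\lambda^2)}\le p\,e^{-c/\lambda^2}.
\end{equation}

\emph{Step 4: conclusion.} The events in \eqref{e.two} and \eqref{e.gap} are preserved when $V(0)$ is lowered, so \eqref{e.transfer} applies to them. Combine this with \eqref{e.center} and $E_2(S)\ge E_2(\cB)$. Outside a set of $\nu_S$-mass $C\lambda^{21}p$, we find that (iii) holds, the deep sites of $\cB$ are within distance $r$ of one another, and
\[
\psi(0)^2>\lambda^{40},\qquad E=E_1(S)<E_2(S)-r^{-2}.
\]
Some deep site lies within distance $r$ of $0$, since otherwise \eqref{e.decay} would give $|\psi(0)|\le e^{-cr}$. This proves (i). A unit vector $f$ on $S$ with $f(0)=0$ satisfies $\langle f,\psi\rangle^2\le1-\psi(0)^2$. Hence $\langle f,(H_S-E)f\rangle\ge r^{-2}\lambda^{40}\ge\lambda^{41}$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.couple}]
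We first work on $\cG$. Suppose that the ground state of $H_{\cB\setminus\{0\}}$ has energy at most $E+\lambda^{41}$. By (i) and \eqref{e.decay}, it is $O(e^{-cr})$ outside $[-3r,3r]^2$. Restricting it to $\cC$ changes its energy by $O(e^{-cr})$. In view of (ii), we conclude that in every case
\[
H_{\cB\setminus\{0\}}-E\ge\lambda^{42},\qquad\text{and hence}\qquad 0\le\varphi_\cB\le C\lambda^{-42}.
\]
By \eqref{e.decay} again, $\varphi_\cB\le e^{-cr}$ outside $\cC$. The difference $\varphi_\cB-\varphi_\cC$ vanishes at $0$ and solves the eigenvalue equation in $\cC\setminus\{0\}$. By (ii), it is $O(e^{-cr})$ on $\cC$. Therefore $|V_\cB-V_\cC|\le e^{-cr}$ and $|V_\cB|\le C\lambda^{-43}$, so that
\[
\rho_1(V_\cB)=\big(1+O(e^{-cr})\big)\rho_1(V_\cC)\qquad\text{on }\cG .
\]
With Lemmas~\ref{l.torus} and~\ref{l.well}, this shows that the normalized measures $\nu_\T$, $\nu_\cB$ and $\nu_\cC$ are within $C\lambda$ of one another in total variation. Each gives $\cG$ probability at least $1-C\lambda$.

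Under normalized $\nu_\cC$, the potential outside $\cC$ is exactly i.i.d.\ Gaussian. So sample $V$ from normalized $\nu_\T$, and replace its values in $\cC$ by independent Gaussians. On $\cB$, the result can be coupled to agree with an i.i.d.\ potential $\widetilde V$ with probability at least $1-C\lambda$. At the same cost, we may assume that $\cG$ holds, that the first conclusion of Lemma~\ref{l.torus} holds, and that $|\lambda\widetilde V|<|E|/2$ on $\cB$.

Since $\varphi_\cB\ge0$, the eigenvalue equation and (iii) give $\varphi_\cB(x)\ge c\,\varphi_\cB(x')$ for all $x\in\cB\setminus\{0\}$ and $x'\sim x$. Thus $\varphi_\cB(y)\ge e^{-C|y|}$ on $\cB$. In the same way, $ce^{-C|y|}\le\widetilde G_\cB(0,y)\le C$. On $\cC$ we therefore have
\begin{equation}\label{e.ratio}
e^{-Cr}\le\varphi_\cB(y)/\widetilde G_\cB(0,y)\le e^{Cr}.
\end{equation}
On $\cB\setminus\cC$ the two functions solve the same equation, and both vanish outside $\cB$. The Green function of $\cB\setminus\cC$ is nonnegative, so \eqref{e.ratio} extends to all of $\cB$. Finally, for $|y|\le\lambda^{-5}$, the error $e^{-c\lambda^{-6}}$ in Lemma~\ref{l.torus} is at most $\frac12\varphi_\cB(y)$. We may thus replace $\varphi_\cB$ by $\varphi_\T$ in \eqref{e.ratio}, which completes the proof.
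\end{proof}

\end{document}
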